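\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Rad}{Rad}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title{Isoperimetry and volume of balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gromov conjectured that the universal cover of a Riemannian $n$-torus contains, for
every $R$, a ball of radius $R$ with at least the Euclidean volume. We prove this up to
a factor that tends to $1$ as $n\to\infty$, for all enlargeable manifolds. Earlier
bounds lost a factor of about $n^{n/2}$. The proof rests on a sharp theorem, valid in
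every dimension, that takes the place of uniformization: a closed enlargeable manifold
has a conformal metric, possibly degenerate, whose lift to the universal cover satisfies
the Euclidean isoperimetric inequality.
\end{abstract}
\maketitle

\section{Introduction}

A Riemannian $n$-manifold that is `large in all $n$ directions' should contain balls of
large volume. A thin cylinder $S^1\times\R$ has unit balls of small area, but it is large
in one direction only. On the other hand, if we put any metric on a torus and pass to the
universal cover, we expect that some balls are at least as big as in the flat case.

Let $V_M(R)$ be the supremum of the volumes of the balls of radius $R$ in $M$, and let
$\omega_n$ be the volume of the Euclidean unit ball. Guth \cite{Gu3}, \cite{Gu4} showed
that $V_M(R)\geq\epsilon_nR^n$ if the filling radius or the $(n-1)$-Uryson width of $M$
exceeds $R$. Papasoglu \cite{Pa} found a short proof by cutting $M$ repeatedly along
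separating sets of almost least area. Nabutovsky \cite{Na} refined this method and
obtained $\epsilon_n$ of order $1/n!$, up to an exponential factor. For tori a bound of
this order is already in \cite{Gu2}. These are the best constants we know of, and they
fall short of $\omega_n$ by a factor $n^{n/2}e^{O(n)}$.

Gromov \cite{Gr1} conjectured that large manifolds satisfy $V_M(R)\geq\omega_nR^n$ for all
$R$. For universal covers of tori this is called the \emph{generalized Geroch conjecture}
\cite{Gu1}. As $R\to0$ it becomes the theorem of Schoen--Yau and Gromov--Lawson that a
torus has no metric of positive scalar curvature \cite{SY}, \cite{GL}. As $R\to\infty$ it
becomes a theorem of Burago--Ivanov \cite{BI}. Chodosh--Vikman \cite{CV} recently proved
it for $n=2$, using the uniformization theorem in an essential way.

We measure largeness as follows. Let $M$ be a complete connected oriented Riemannian
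manifold of dimension $n\geq2$. Its \emph{hyperspherical radius} $\Rad(M)$ is the supremum
of the $L$ for which there is a smooth $1$-Lipschitz map of non-zero degree, constant
outside a compact set, from $M$ to the round $n$-sphere of radius $L$. A closed connected
manifold is \emph{enlargeable} if it has covers of arbitrarily large hyperspherical
radius. We impose no spin condition. Tori and closed manifolds of non-positive curvature
are enlargeable, and so is any closed oriented manifold that maps to one of these with
non-zero degree. The property does not depend on the metric \cite{GL}.

We show that Gromov's constant is correct up to a factor that tends to $1$.

\begin{Thm}\label{balls}
There is an absolute constant $C$ such that, for all $n\geq 2$ and $R>0$, every complete
Riemannian $n$-manifold $M$ with $\Rad(M)>3^nR$ satisfies
$$V_M(R)\geq\Big(1-C\,\frac{\log^3n}{\sqrt n}\Big)\,\omega_nR^n .$$
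\end{Thm}

\begin{Cor}\label{torus}
The same bound holds for all $R>0$ in the universal cover of any closed enlargeable
Riemannian $n$-manifold. There is a constant $c>0$, independent of $n$, such that
$V_{\tilde T}(R)\geq c\,\omega_nR^n$ for every Riemannian $n$-torus $T$ and all $R>0$.
\end{Cor}

Indeed, balls in the universal cover have at least the volume of their images in any
other cover. For the second statement, the finitely many dimensions in which the factor
is below $1/2$ are covered by \cite[Corollary 3]{Gu3}.

The main step is sharp in every dimension. By uniformization and Weil's isoperimetric
inequality, a closed orientable surface of positive genus has a conformal metric whose
universal cover satisfies $\text{length}^2\geq4\pi\cdot\area$. In higher dimensions a
conformal class need not contain a metric of non-positive curvature. The isoperimetric
statement survives all the same.

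\begin{Thm}\label{iso}
Let $(M,g)$ be a closed enlargeable $n$-manifold and let $q=n/(n-1)$. There is a non-zero
function $\sigma\geq0$ in $L^q(M)$ whose lift to the universal cover satisfies
$$\int_{\tilde M}\sigma|\nabla u|\,d\vol\ \geq\
n\omega_n^{1/n}\Big(\int_{\tilde M}|\sigma u|^q\,d\vol\Big)^{1/q}$$
for every compactly supported Lipschitz function $u$. For any $\delta>0$ one can take
$\sigma$ smooth at the cost of a factor $1-\delta$ on the right.
\end{Thm}

In the metric $g'=\sigma^{2/(n-1)}g$ areas are weighted by $\sigma$ and volumes by
$\sigma^q$. So this is the functional form of the Euclidean isoperimetric inequality for
$g'$. For the smooth weight it gives
$$\area_{g'}(\partial\Omega)\geq(1-\delta)\,n\omega_n^{1/n}\vol_{g'}(\Omega)^{(n-1)/n}$$
for all bounded smooth domains $\Omega\subset\tilde M$. We allow $\sigma$ to vanish on part
of $M$. Small balls at a Lebesgue point of $\sigma$ show that the constant cannot be
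improved.

We do not prove the conjecture itself in any fixed dimension $n\geq3$. Theorem
\ref{balls} has content only for large $n$, and its hypothesis is stronger than a lower
bound on the Uryson width.

Here is the idea of the proof. Suppose that $M$ is covered by bounded sets which, on
average at each point, have less boundary than the Euclidean inequality allows. As in
\cite{Pa}, \cite{Gu2} and \cite{SY} we cut $M$ by a hypersurface, cut the hypersurface
again, and continue until only points are left. We do not minimize area. Instead we pair
each set of the cover with a Euclidean ball, and each time we cut $M$ we cut all these
balls by hyperplanes. The positions of the hyperplanes determine the hypersurface. We
choose them so that, with suitable weights, each set has a smaller section than its
ball. Then the isoperimetric defect passes to the hypersurface with no loss. No defect is
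possible at a point, so the last cut is empty, and this cannot happen if $M$ is large.
Duality now produces $\sigma$.

The accounting in this argument is that of Gromov's proof of the isoperimetric inequality
by the Knothe map \cite{Gr2}. The weights play the part of the positive Jacobi fields in
\cite{SY}, \cite{GL}. The hypersurfaces resemble the nonlocal minimal surfaces of
\cite{CRS}, but they depend on finitely many parameters and are smooth by Sard's theorem.

Section 2 contains the cutting argument and section 3 the proof of Theorem \ref{iso}. To
get Theorem \ref{balls} we must return from $g'$ to $g$ with no control on the oscillation
of $\sigma$. An entropy estimate, proved in section 4, takes us to radii slightly smaller
than $R$. Section 5 closes the remaining gap.

\section{Cutting by hypersurfaces}

The following lemma replaces the stability of a minimal hypersurface. Inequalities between
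vectors are meant coordinatewise.

\begin{Lem}\label{monotone}
Let $T:(0,1)^m\to[0,\theta]^m$ be order preserving, where $\theta<1$. Suppose that almost
every point has a neighborhood on which $T$ is $C^1$. Then there are such a point $p$ and a
vector $v>0$ with $DT(p)v<v$.
\end{Lem}

\begin{proof}
It is enough to find $p$ where the non-negative matrix $DT(p)$ has spectral radius less
than $1$, since we may then take $v=\sum_{i\geq0}DT(p)^i\mathbf 1$, where
$\mathbf 1=(1,\dots,1)$.

Pick $\kappa>1$ and $\delta>0$ with $\kappa\theta+5\delta<1$ and set
$Q=[\delta,1-\delta]^m$. For small $\eta>0$ let $T_\eta$ be the mollification of $\kappa T$
at scale $\eta$, plus $\eta(p_1+\dots+p_m)\mathbf 1$. Near $Q$ this map is smooth, all
entries of its derivative are positive, and its values lie in $[0,\kappa\theta+\delta]^m$.
Let $E_\eta\subset Q$ be the closed set where $DT_\eta$ has spectral radius at most $1$.

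For $s\in(\delta,2\delta)^m$ the map $T_\eta+s$ is order preserving and sends $Q$ into its
interior. By the Knaster--Tarski theorem it has a fixed point $p$ that lies below every
$p'\in Q$ with $T_\eta(p')+s\leq p'$. We claim that $p\in E_\eta$. If not, by the
Perron--Frobenius theorem $DT_\eta(p)$ has an eigenvector $w>0$ with eigenvalue greater
than $1$. Then $p'=p-tw$ satisfies $T_\eta(p')+s\leq p'$ for small $t>0$, a contradiction.

So the image of $E_\eta$ under $\mathrm{id}-T_\eta$ contains $(\delta,2\delta)^m$. On
$E_\eta$ we have $|\det(\mathrm{id}-DT_\eta)|\leq2^m$, so $E_\eta$ has measure at least
$(\delta/2)^m$. Hence the points that lie in $E_{1/i}$ for infinitely many $i$ form a set of
positive measure. Choose one near which $T$ is $C^1$. There $DT_{1/i}\to\kappa DT$, so $DT$
has spectral radius at most $1/\kappa$.
\end{proof}

\begin{Prop}\label{cut}
Let $X$ be a Riemannian manifold of dimension $k\geq1$ without boundary, not necessarily
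complete or connected, and let $F=(F_1,\dots,F_k):X\to\R^k$ be smooth. Let
$u_1,\dots,u_m\geq0$ be smooth functions with $\sum u_j>0$. Let $r_j>0$ and let
$\mu_j\geq0$ be continuous compactly supported functions with
$\int_X\mu_j\,d\vol<\omega_kr_j^k$. Then there are vectors $z_j\in\R^k$ with $|z_j|<r_j$
such that
\begin{equation}\label{pointwise}
k\sum_ju_j\mu_j^{1/k}\leq\sum_jr_j|\nabla u_j|+\sum_{i=1}^k|\nabla F_i|
\end{equation}
at every zero of the map $F+\sum_ju_jz_j$.
\end{Prop}

\begin{proof}
For $t\in\prod_j(-r_j,r_j)$ set
$$h_t=F_1+\sum_jt_ju_j,\qquad W_j(t)=\int_{\{h_t>0\}}\mu_j\,d\vol .$$
The map $W$ is order preserving. Since $(x,t)\mapsto h_t(x)$ is a submersion, $0$ is a
regular value of $h_t$ for almost every $t$. Near such a $t$ the map $W$ is $C^1$, and
$$\frac{\partial W_j}{\partial t_i}=\int_\Sigma\frac{\mu_ju_i}{|\nabla h_t|},
\qquad\text{where }\Sigma=\{h_t=0\}.$$
Let $A_j(t_j)$ be the volume of the part of the ball of radius $r_j$ in $\R^k$ where the
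first coordinate is less than $t_j$. Then $A_j'(t_j)=\omega_{k-1}s_j^{k-1}$, where
$s_j=(r_j^2-t_j^2)^{1/2}$ and $\omega_0=1$. We apply Lemma \ref{monotone} to
$T_j=W_j/(\omega_kr_j^k)$ in the coordinates $p_j=A_j(t_j)/(\omega_kr_j^k)$, which we may do
avoiding the null set of $t$ for which $0$ is a critical value, as the proof of the lemma
gives a set of positive measure. We obtain a regular $t$ and numbers $\tau_j>0$ such that
$$\int_\Sigma\mu_j\,\frac{\sum_i\tau_iu_i}{|\nabla h_t|}<\omega_{k-1}s_j^{k-1}\tau_j
\qquad\text{for all }j.$$
Define positive functions on the hypersurface $\Sigma$ by
$\lambda_j=\tau_j|\nabla h_t|/\sum_i\tau_iu_i$. Then
\begin{equation}\label{mass}
\int_\Sigma\mu_j/\lambda_j<\omega_{k-1}s_j^{k-1}.
\end{equation}
If $\nu=\nabla h_t/|\nabla h_t|$, we also have on $\Sigma$
\begin{equation}\label{normal}
\sum_ju_j\lambda_j=|\nabla h_t|=\partial_\nu h_t\leq|\nabla F_1|+\sum_jt_j\,\partial_\nu u_j .
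\end{equation}

We argue by induction on $k$. If $k=1$ then $\Sigma$ is discrete and \eqref{mass} gives
$\mu_j\leq\lambda_j$ at each of its points. So \eqref{normal} proves \eqref{pointwise} with
$z_j=t_j$.

If $k\geq2$, then by \eqref{mass} the inductive hypothesis applies to $\Sigma$ with the
functions $u_j$ and $\mu_j/\lambda_j$, the radii $s_j$ and the map $(F_2,\dots,F_k)$. It
gives vectors $z_j'\in\R^{k-1}$ with $|z_j'|<s_j$, and we set $z_j=(t_j,z_j')$. A zero of
$F+\sum u_jz_j$ lies in $\Sigma$, and there
$$(k-1)\sum_ju_j(\mu_j/\lambda_j)^{1/(k-1)}\leq
\sum_js_j|\nabla^\Sigma u_j|+\sum_{i\geq2}|\nabla F_i| .$$
We add this to \eqref{normal}. By the arithmetic-geometric mean and Cauchy--Schwarz
inequalities,
$$\lambda_j+(k-1)(\mu_j/\lambda_j)^{1/(k-1)}\geq k\mu_j^{1/k},\qquad
t_j\,\partial_\nu u_j+s_j|\nabla^\Sigma u_j|\leq r_j|\nabla u_j| ,$$
and \eqref{pointwise} follows.
\end{proof}

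\section{The isoperimetric inequality}

{\bf Notation}. From now on all integrals and $L^p$ norms on $n$-manifolds are taken with
respect to $\vol/\omega_n$. We write $V(x,s)$ for the measure of the open ball $B(x,s)$.
In $\R^n$ we then have $V(x,s)=s^n$, and the isoperimetric constant is $n$. We set
$q=n/(n-1)$. A \emph{test function} is a non-negative Lipschitz function with compact
support.

\begin{Prop}\label{weight}
Let $M$ be a complete $n$-manifold with $\Rad(M)>L$ and let $\varepsilon=3n/L$. There is a
compactly supported $\sigma\geq0$ in $L^q(M)$ with $\int\sigma=1$ such that the functional
$$D(u)=\int\sigma|\nabla u|-n\int_0^\infty\|\sigma1_{\{u>t\}}\|_q\,dt$$
satisfies, for every finite family of test functions,
\begin{equation}\label{deficit}
\sum_jD(u_j)\geq-\varepsilon\,\sup\sum_ju_j .
\end{equation}
\end{Prop}

\begin{proof}
Take a $1$-Lipschitz map of non-zero degree to the sphere of radius $L$ that sends the
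complement of a compact set to the south pole. Let $X$ be the preimage of the open
northern hemisphere. Projecting to the equatorial disc and rescaling, we get a proper map
$F$ of non-zero degree from $X$ to the open ball of radius $3$ in $\R^n$, with
$\sum|\nabla F_i|\leq\varepsilon$. The set $X_0=\{|F|\leq2\}$ is compact.

Let $\mathcal H\subset C(X_0)$ consist of the finite sums
$$h=\sum_j\big(|\nabla u_j|-nu_jf_j\big),$$
where the $u_j$ are smooth test functions with $\sum u_j\leq1$, and the $f_j\geq0$ are
continuous with $\|f_j\|_n<1$. This set is convex, since families can be scaled and
concatenated.

We claim that $\max_{X_0}h\geq-\varepsilon$ for every $h\in\mathcal H$. Let
$\chi:X\to[0,1]$ be continuous, compactly supported and equal to $1$ on $X_0$. Apply
Proposition \ref{cut} with all $r_j=1$ and $\mu_j=\chi f_j^n$, adding the pair $u_0=1$,
$\mu_0=0$. As $|\sum u_jz_j|<2$, the zeros of $F+s\sum u_jz_j$ lie in $X_0$ for
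$0\leq s\leq1$. By homotopy invariance of the degree there is a zero for $s=1$. At this
point \eqref{pointwise} says that $h\geq-\varepsilon$.

By the Hahn--Banach theorem we can separate $\mathcal H$ from the open convex set of
functions that are everywhere less than $-\varepsilon$. This gives a probability measure
$\sigma$ on $X_0$ with $\int h\,d\sigma\geq-\varepsilon$ for all $h\in\mathcal H$. Taking a
single $u$ equal to $1$ near $X_0$ we see that $n\int f\,d\sigma\leq\varepsilon\|f\|_n$ for
all continuous $f\geq0$. So $\sigma$ has a density in $L^q$, which we also call $\sigma$.
Optimizing over the $f_j$ and scaling, we obtain
\begin{equation}\label{sobolev}
n\sum_j\|\sigma u_j\|_q\leq\sum_j\int\sigma|\nabla u_j|+\varepsilon\sup\sum_ju_j .
\end{equation}
This extends to all test functions, as they are uniform limits of smooth ones with
gradients converging in $L^n$. Finally we apply \eqref{sobolev} to the layers
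$\min\{(u_j-i\delta)_+,\delta\}$, $i=0,1,\dots$ These add up to $u_j$, the norms of their
gradients add up to $|\nabla u_j|$ almost everywhere, and the $i$-th layer is at least
$\delta1_{\{u_j>(i+1)\delta\}}$. Letting $\delta\to0$ gives \eqref{deficit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{iso}]
Let $\Gamma=\pi_1(M)$. For each $L$ take a cover $M_L=\Gamma_L\backslash\tilde M$ with
$\Rad(M_L)>L$. Let $\sigma_L$ be the weight of Proposition \ref{weight}, viewed also as a
function on $\tilde M$. The sum over cosets
$$\bar\sigma_L=\sum_{\Gamma_L\gamma}\sigma_L\circ\gamma$$
is locally finite and $\Gamma$-invariant, and it descends to a probability density on $M$.

Let $u$ be a test function on $\tilde M$. Each coset gives a test function
$u_\gamma(x)=\sum_{\beta\in\Gamma_L}u(\gamma^{-1}\beta x)$ on $M_L$. The sum of the
$u_\gamma$ is at most $C(u)=\sup\sum_{\gamma\in\Gamma}u\circ\gamma$, and only finitely many
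of their supports meet the support of $\sigma_L$. Since $(\sum a_i)^q\geq\sum a_i^q$ for
$a_i\geq0$, unfolding the integrals gives
$$\|\sigma_Lu_\gamma\|_q\geq\|(\sigma_L\circ\gamma)u\|_q,\qquad
\int_{M_L}\sigma_L|\nabla u_\gamma|\leq\int_{\tilde M}(\sigma_L\circ\gamma)|\nabla u| .$$
So \eqref{sobolev} and the triangle inequality yield
$$n\|\bar\sigma_Lu\|_q\leq\int_{\tilde M}\bar\sigma_L|\nabla u|+3nC(u)/L .$$
Choosing one $u$ that equals $1$ on a fundamental domain, we see that $\bar\sigma_L$ stays
bounded in $L^q(M)$ as $L\to\infty$. Let $\sigma$ be a weak limit of a subsequence. It has
integral $1$, and $n\|\sigma u\|_q\leq\int\sigma|\nabla u|$ for all test functions, by weak
lower semicontinuity of the norm. For $u$ of either sign we use $|u|$.

To smooth $\sigma$, take vector fields $Y_1,\dots,Y_N$ spanning $TM$, and let $\phi_t$ be
the time-one flow of $\sum t_iY_i$. For small $t\in\R^N$ it lifts to a diffeomorphism of
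$\tilde M$ with bi-Lipschitz constant close to $1$. So $\sigma\circ\phi_t$ satisfies the
inequality with a factor $1-\delta$. By Minkowski's inequality so does the average of these
functions against a smooth bump function of $t$. This average is smooth, because
$t\mapsto\phi_t(x)$ is a submersion near $0$ for each $x$.
\end{proof}

\section{An entropy estimate}

In this section and the next $n$ is larger than an absolute constant, $R=1$, and
$\Rad(M)>3^n$. We fix $\sigma$ as in Proposition \ref{weight}, with
$\varepsilon=3n/3^n\leq e^{-n}$, and we denote its support by $S$. We set
$$\ell=\log n,\qquad b=\frac n2+6\ell\sqrt n,\qquad r_1=\sqrt{\frac n{2b}},\qquad
I=\Big[\frac n2-\ell\sqrt n,\ \frac n2+\ell\sqrt n\Big],$$
$$G=\int_0^\infty(2s/n)^{n/2}e^{-s}\,ds,\qquad G_0=\int_I(2s/n)^{n/2}e^{-s}\,ds .$$
Note that $Gr^n=\int_{\R^n}e^{-n|x|^2/2r^2}$. Stirling's formula gives $G\geq e^{-n/2}$,
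and the Chernoff bound for the Gamma distribution gives $\log G_0\geq\log G-1/n$.

Our goal is the next inequality. It involves only pairs of points at distance less than
$1$, and it allows an arbitrary weight $a$. We will need both features.

\begin{Prop}\label{gauss}
If $a$ is a measurable function on $M$ bounded between two positive constants, then
$$\iint_{d(x,y)<1}\sigma(x)a(y)\,e^{-nd(x,y)^2/2r_1^2}\ \geq\
Gr_1^n\exp\Big(\int\sigma\log a-\frac4n\Big).$$
\end{Prop}

We integrate a logarithmic Sobolev inequality over scales. This is Herbst's argument,
which is used for volume growth in \cite{BCL}. The terms involving $\log\sigma$ cancel if
the kernel has both marginals equal to $\sigma$, and we arrange this by a scaling as in
\cite{Si}. The truncation at distance $1$ makes the gradient of the kernel large. To deal
with this we measure the entropy of one function $u$ and the gradient of another function
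$U$.

\begin{Lem}\label{lsi}
Let $u,U$ be test functions with the same zero set, such that $u\log U$ is bounded on
$S\cap\{u>0\}$ and $p=\int\sigma u>0$. There is a continuous function $\psi:[0,\infty)\to I$
such that, with $\phi=\sqrt{2\psi/n}$ and $\Phi(t)=\int_0^t\phi$, we have for all $r>0$
\begin{multline*}
\int\sigma\Big(r\phi(U)|\nabla U|-u\psi(U)-nu\log\frac Uu-u\log\frac{\sigma u}p\Big)\\
\geq p\big(n+\log(G_0r^n)\big)+rD(\Phi(U)).
\end{multline*}
\end{Lem}

\begin{proof}
Choose a random point $x$ with density $\rho=\sigma u/p$, and then a number $T$ uniformly
in $(0,U(x))$. The joint density is $\pi(x,t)=\rho(x)/U(x)$ for $0<t<U(x)$. Let $f$ be the
density of $T$. It is non-increasing, so $tf(t)\leq1$. Define $\psi$ by
$$\frac1{G_0}\int_{\psi(t)}^{\max I}(2s/n)^{n/2}e^{-s}\,ds=\int_0^tf .$$
Then $\psi$ is non-increasing and absolutely continuous, and
$f=|\psi'|\phi^ne^{-\psi}/G_0$ almost everywhere.

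When $f(t)>0$ the function $(\pi(\cdot,t)/f(t))^{1/n}$ has $L^n$ norm $1$. So by
H\"older's inequality
\begin{align*}
r\int\sigma\phi(U)|\nabla U|-rD(\Phi(U))
&=rn\int_0^\infty\phi(t)\|\sigma1_{\{U>t\}}\|_q\,dt\\
&\geq rn\iint\phi(t)\,\sigma(x)\Big(\frac{\pi(x,t)}{f(t)}\Big)^{1/n}\\
&=pn\,\E\bigg[\frac Uu\Big(\frac{G_0r^n\rho\,e^{\psi(T)}}{U|\psi'(T)|}\Big)^{1/n}\bigg].
\end{align*}
Since $w\geq1+\log w$, the last expression is at least $p$ times
$$n+\log(G_0r^n)+\E\Big[n\log\frac Uu+\log\rho+\psi(T)-\log\frac UT-\log\big(T|\psi'(T)|\big)\Big].$$
Now $\E\log(U/T)=1$ and $-\log(T|\psi'(T)|)\geq1+T\psi'(T)$. Also
$\E[\psi(T)+T\psi'(T)]=\E\,\psi(U)$, because $T$ is uniform in $(0,U)$. So the last three
terms contribute at least $\E\,\psi(U)$, and the lemma follows.
\end{proof}

We will use the truncated exponentials
$$\Lambda(c)=\big(1-e^{(c-b)/\sqrt n}\big)_+,\qquad
k(c)=e^{-c}\Lambda(c)^{\sqrt n-1},\qquad K(c)=\Lambda(c)k(c).$$
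The functions $k$ and $K$ are $C^1$ and non-increasing, they vanish exactly for $c\geq b$,
and $K'=-k$. Given points $y_1,\dots,y_m\in M$, a vector $t\in\R^m$ and $r>0$, we put
$$c_i(x)=\frac{n\,d(x,y_i)^2}{2r^2},\qquad Z=\sum_je^{t_j}k(c_j),$$
and on the set $\{Z>0\}$ we define two partitions of unity
$$u_i=\frac{e^{t_i}k(c_i)}Z,\qquad U_i=\frac{e^{t_i}K(c_i)}{\sum_je^{t_j}K(c_j)} .$$

\begin{Lem}\label{kernel}
At almost every point of $\{Z>0\}$, for all $\psi_i\in I$ and $\phi_i=\sqrt{2\psi_i/n}$,
$$\sum_i\Big(r\phi_i|\nabla U_i|-u_i\psi_i-nu_i\log\frac{U_i}{u_i}-u_i\log k(c_i)\Big)
\leq r\,\partial_r\log Z+\frac2n .$$
\end{Lem}

\begin{proof}
Fix a point where all $c_i$ are differentiable. Indices with $c_i\geq b$ contribute nothing
and we discard them. We write $\av f=\sum u_if_i$ and set
$$\Lambda_i=\Lambda(c_i),\quad\lambda_i=\frac{\Lambda_i}{\av\Lambda},\quad
\alpha_i=\frac{\Lambda_i}{\av\Lambda^2},\quad\xi_i=\frac1{\Lambda_i}-1,\quad
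w_i=\frac rn\nabla c_i .$$
Then $U_i=\lambda_iu_i$, $\av\lambda=1$ and $\frac n2|w_i|^2\leq c_i$. From $K'=-k$ we get
$r\nabla U_i=-nu_i(w_i-\lambda_i\av w)/\av\Lambda$. So by the arithmetic-geometric mean
inequality
$$\sum_ir\phi_i|\nabla U_i|\leq\av{\psi\alpha}+
\frac n2\Big\langle\frac{|w-\lambda\av w|^2}\Lambda\Big\rangle .$$
The last average equals $\av{|w|^2/\Lambda}-|\av w|^2/\av\Lambda$. Hence
\begin{equation}\label{one}
\sum_ir\phi_i|\nabla U_i|\leq\av{\psi\alpha}+\av{c(1+\xi)} .
\end{equation}

Next, $|\alpha-1|\leq(\alpha-\Lambda)+(1-\Lambda)$ and $\av\alpha=1/\av\Lambda$. Both
$1/\av\Lambda-1$ and $1-\av\Lambda$ are at most $\av\xi$, so $\av{|\alpha-1|}\leq3\av\xi$.
Since $|\psi_i-n/2|\leq\ell\sqrt n$,
\begin{equation}\label{two}
\av{\psi\alpha}-\av\psi\leq\frac n2\Big(\frac1{\av\Lambda}-1\Big)+3\ell\sqrt n\,\av\xi .
\end{equation}

For $\lambda>0$ one has $\lambda-1-\log\lambda\leq\max(1,\lambda)(\lambda-1)^2/(2\lambda)$.
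Here $\max(1,\lambda_i)\leq1/\av\Lambda$, so
\begin{equation}\label{three}
-n\av{\log\lambda}\leq\frac n{2\av\Lambda}\big(\av{1/\lambda}-1\big)
=\frac n2\Big(1+\av\xi-\frac1{\av\Lambda}\Big).
\end{equation}

Finally $-\log k(c_i)\leq c_i+\sqrt n\,\xi_i$, and
$$r\,\partial_r\log Z=\av{-2ck'(c)/k(c)}=\av{2c+2(1-n^{-1/2})c\,\xi}.$$
We combine these with \eqref{one}, \eqref{two} and \eqref{three}. The left side of the
lemma exceeds $r\,\partial_r\log Z$ by at most
$$\Big\langle\xi\Big(\frac n2+3\ell\sqrt n+\sqrt n+\frac{2c}{\sqrt n}-c\Big)\Big\rangle
\leq\big\langle\xi\,(b-2\ell\sqrt n-c)\big\rangle ,$$
where we used $c<b\leq n$ and $\ell\geq3$. A term on the right is positive only if
$b-c_i>2\ell\sqrt n$, and then $\xi_i\leq1/(n^2-1)$. So the right side is at most
$n/(n^2-1)\leq2/n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gauss}]
Let $0<r_0<r_1$ and let $y_1,\dots,y_m$ be a maximal $r_0$-separated subset of $S$. As $S$
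is compact, $mr_0^n$ is bounded independently of $r_0$. Partition $S$ into Borel sets $Q_i$
with $S\cap B(y_i,r_0/2)\subset Q_i\subset B(y_i,r_0)$, and let $\nu_i=\int_{Q_i}\sigma>0$.
On $[r_0,r_1]\times\R^m$ consider the $C^1$ function
$$J(r,t)=\int\sigma\log\frac Z\sigma-\sum_i\nu_i(t_i-\log\nu_i)-\log(Gr^n).$$
On $Q_i$ we have $Z\geq e^{t_i}k(n/2)>0$. Since $\sum\nu_i\log\nu_i\geq-\log m$,
$$J(r,t)\geq\log k(n/2)-\int\sigma\log\sigma-\log(Gmr^n).$$
So $J$ is bounded below, and $J(r_0,t)\geq-C_0$ with $C_0\geq0$ independent of $r_0$ and
$t$. We claim that
\begin{equation}\label{claim}
r\,\big(J(r,t)+4/n\big)\geq-C_0r_0\qquad\text{on }[r_0,r_1]\times\R^m .
\end{equation}

Suppose not. For $\delta>0$ let $(r,t)$ minimize $r(J+4/n)+\delta|t|^2$. As $\delta\to0$
the minimum tends to the infimum of $r(J+4/n)$. So $\delta|t|^2\to0$, and $r>r_0$ for small
$\delta$. Differentiating in $r$ we find
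\begin{equation}\label{min}
J+r\,\partial_rJ\leq-4/n .
\end{equation}
Differentiating in $t_i$ gives $r(p_i-\nu_i)=-2\delta t_i$, where $p_i=\int\sigma u_i>0$.
It follows that $p_i\to\nu_i$ and $\sum t_i(p_i-\nu_i)\to0$ as $\delta\to0$.

Multiply all $u_i$ and $U_i$ by a Lipschitz cutoff with values in $[0,1]$, equal to $1$
near $S$ and supported in $\{Z>0\}$. We apply Lemma \ref{lsi} to each pair $u_i,U_i$ and sum
over $i$. As $\sum\Phi_i(U_i)\leq2$ and $r\leq1$, by \eqref{deficit} the right sides add up
to at least
$$n+\log(Gr^n)-1/n-2\varepsilon .$$
On the left we write $\log(\sigma u_i/p_i)=\log k(c_i)+(t_i-\log p_i)-\log(Z/\sigma)$. By
Lemma \ref{kernel} the left sides add up to at most
\begin{multline*}
\int\sigma\,r\,\partial_r\log Z+\frac2n+\int\sigma\log\frac Z\sigma-\sum_ip_i(t_i-\log p_i)\\
=r\,\partial_rJ+n+\frac2n+J+\log(Gr^n)+o(1)
\end{multline*}
as $\delta\to0$. Therefore $J+r\,\partial_rJ\geq-3/n-2\varepsilon-o(1)$. This contradicts
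\eqref{min} and proves \eqref{claim}.

Now take $r=r_1$ and $e^{t_i}=\int_{Q_i}a$. By Jensen's inequality
$\nu_i(t_i-\log\nu_i)\geq\int_{Q_i}\sigma\log(a/\sigma)$ and
$\int\sigma\log Z\leq\log\int\sigma Z$. So \eqref{claim} gives
$$\log\int\sigma Z\geq\int\sigma\log a+\log(Gr_1^n)-\frac4n-\frac{C_0r_0}{r_1}.$$
As $r_0\to0$ the integral $\int\sigma Z$ tends to
$\iint_{S\times S}\sigma(x)a(y)k\big(nd(x,y)^2/2r_1^2\big)$. The integrand vanishes for
$d(x,y)\geq1$ by the choice of $r_1$, and $k(c)\leq e^{-c}$. The proposition follows.
\end{proof}

\section{Volume of balls}

Let $V_0=\sup_xV(x,1)$. To prove Theorem \ref{balls} we may assume that $V_0\leq1$. For a
Borel set $A\subset M$ we put
$$W(y,s)=\int_{B(y,s)}\sigma,\qquad N_A(s)=\int_AW(y,s)\,dy .$$
The function $N_A$ is continuous and non-decreasing. By Fubini's theorem
$N_A(s)\leq N_M(s)=\int\sigma(x)V(x,s)\,dx$. In particular $N_A(1)\leq V_0$.

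\begin{Lem}\label{growth}
Let $0<s_0<1$ and let $\tau$ be positive and continuous on $[s_0,1]$. Suppose that
$V(y,s)\leq\tau(s)^n$ for all $y\in A$ and $s\in[s_0,1]$. Then on this interval
$$N_A(s)\leq V_0\exp\Big(-n\int_s^1\frac{dt}{\tau(t)}\Big)+\varepsilon .$$
\end{Lem}

\begin{proof}
Only points within distance $1$ of $S$ contribute, so we may assume that $A$ is bounded.
Let $w\geq0$ be continuous with support in $(s_0,1)$ and set $u_y(x)=\int_{d(x,y)}^\infty w$.
For $y\in A$, H\"older's inequality gives $W(y,s)\leq\tau(s)\|\sigma1_{B(y,s)}\|_q$. So
$$D(u_y)\leq\int\sigma(x)\,w(d(x,y))\,dx-n\int\frac{w(s)W(y,s)}{\tau(s)}\,ds .$$
The right side is continuous in $y$. Partition $A$ into small sets $A_i$ of measure $|A_i|$,
pick $y_i\in A_i$, and apply \eqref{deficit} to the functions $|A_i|u_{y_i}$. As the
partition gets finer their sum converges uniformly to $\int_Au_y\,dy$, which is at most
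$V_0\int w\leq\int w$. In the limit
$$\int w\,dN_A-n\int\frac{wN_A}\tau\,ds\geq-\varepsilon\int w\,ds .$$
Thus $dN_A\geq(nN_A/\tau-\varepsilon)\,ds$ as measures on $(s_0,1)$. With the decreasing
function $E(s)=\exp(n\int_s^1dt/\tau)$ this reads $d(EN_A)\geq-\varepsilon E\,ds$.
Integrating from $s$ to $1$ we get $E(s)N_A(s)\leq V_0+\varepsilon E(s)$.
\end{proof}

We use the lemma twice. With $\tau=1$ it shows that few centers have balls much larger than
Euclidean ones at radii close to $1$. The weight $a$ in Proposition \ref{gauss} lets us
discard these centers. For the remaining ones we can take $\tau(s)$ close to $s$, and then
the lemma loses almost nothing.

\begin{proof}[Proof of Theorem \ref{balls}]
By scaling we may take $R=1$. By increasing $C$ we may assume that $n$ is large. Write
$r=r_1$ and $z=12\ell/\sqrt n$, so that $r^{-2}=1+z$, and let $\eta=2z$. Let $m$ be the
probability measure $dm=(ns/r^2)e^{-ns^2/2r^2}ds$ on $(0,\infty)$. Then
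$$P:=\int s^n\,dm=Gr^n\geq e^{-n/2}(1+z)^{-n/2}.$$
In particular $\varepsilon\leq P/n$.

Lemma \ref{growth} with $A=M$ and $\tau=1$ gives
\begin{equation}\label{crude}
N_M(s)\leq e^{-n(1-s)}+\varepsilon\qquad(0<s\leq1).
\end{equation}
We first check that the radii below $1-\eta$ are negligible. For these $r^2-s\geq z$, so
$$-n(1-s)-\frac{ns^2}{2r^2}=-n+\frac{nr^2}2-\frac{n(r^2-s)^2}{2r^2}
\leq-n+\frac{nr^2}2-\frac{nz^2}2 .$$
Since $r^2-1+\log(1+z)\leq z^2/2$, we obtain
\begin{equation}\label{small}
\int_0^{1-\eta}e^{-n(1-s)}\,dm\leq2n\,e^{-nz^2/4}P\leq P/n .
\end{equation}

For $s\in[1-\eta,1]$ inequality \eqref{crude} gives $N_M(s)\leq2e^{n\eta^2}s^n$. Set
$H=6n^3e^{n\eta^2}$, so that $\log H=O(\ell^2)$, and let
$$A=\{y:\ V(y,s)\leq Hs^n\text{ for all }s\in[1-\eta,1]\}.$$
If $y\notin A$ then $V(y,s_j)>Hs_j^n/e$ for one of the radii $s_j=e^{-j/n}$, $j\geq0$, that
lie in $[1-\eta,1]$. There are at most $n$ such radii, so by Markov's inequality
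$$\int_{M\setminus A}\sigma\leq n\cdot\frac{2e\cdot e^{n\eta^2}}H\leq\frac1{n^2}.$$
Let $a=1$ on $A$ and $a=1/H$ elsewhere. Then $\int\sigma\log a\geq-1/n$. With
$N=N_A+N_{M\setminus A}/H$, Proposition \ref{gauss} and Fubini's theorem give
\begin{equation}\label{lower}
\int_0^\infty N(\min(s,1))\,dm\geq e^{-5/n}P .
\end{equation}

Now apply Lemma \ref{growth} to $A$ with $\tau(s)=H^{1/n}s$ on $[1-\eta,1]$. Since
$nH^{-1/n}\geq n-\log H$, it gives $N_A(s)\leq V_0(1-\eta)^{-\log H}s^n+\varepsilon$. Hence
for all $s\geq1-\eta$
$$N(\min(s,1))\leq\big(V_0(1-\eta)^{-\log H}+1/n\big)s^n+\varepsilon .$$
For $s<1-\eta$ we use $N\leq N_M$ together with \eqref{crude} and \eqref{small}.
Substituting in \eqref{lower} and dividing by $P$,
$$e^{-5/n}\leq V_0(1-\eta)^{-\log H}+3/n .$$
Therefore
$$V_0\geq(1-8/n)(1-\eta)^{\log H}\geq1-O\big(\ell^3/\sqrt n\big).$$
As $V_M(1)=\omega_nV_0$, this proves the theorem.
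\end{proof}

\begin{Rem}
Sections 2 and 3 give a short proof that a closed enlargeable manifold has no metric of
positive scalar curvature. It uses no spinors and no regularity theory; see \cite{SY},
\cite{GL}, \cite{BZ} and the references there for the known proofs. Take $\sigma$ from
Theorem \ref{iso} with $\int_M\sigma=1$ and let $N(s)=\int_M\sigma(x)V(\tilde x,s)\,dx$,
with balls taken in $\tilde M$. If the scalar curvature is positive then
$V(\tilde x,s)<s^n$ for all $x$ and all small $s$. The argument of Lemma \ref{growth}, with
$y$ ranging over a fundamental domain and no error term, shows that $N(s)/s^n$ is
non-decreasing for these $s$. This is impossible, since it is less than $1$ and tends to
$1$ as $s\to0$.
\end{Rem}

\end{document}
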